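\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\app}{\mathrm{app}}
\newcommand{\tO}{\widetilde{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the vanishing dissipation limit in magnetohydrodynamics:
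failure of Stewartson's boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
In 1960, Stewartson derived the condition that an ideal conducting fluid should
satisfy at an insulating wall crossed by a magnetic field. It comes from the
Hartmann boundary layer, and it fixes how Alfv\'en waves are reflected.
We prove that this condition does not govern the limit of vanishing viscosity and
resistivity, for any fixed magnetic Prandtl number less than one.
For a fixed smooth initial datum, forces that tend to zero in an arbitrarily
strong Sobolev norm change the limit in $L^2$.

We also prove that, without any force, the limit is not determined by the $L^2$
limit of the initial data. Both results are caused by nonlinear
Tollmien--Schlichting waves, which increase the friction on the wall.
\end{abstract}


\section{Introduction}

This paper concerns the limit of small viscosity $\nu$ and small resistivity $\eta$
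in the equations of incompressible magnetohydrodynamics (MHD),
\begin{gather}
\partial_t u + u\cdot\nabla u + \nabla p = B\cdot\nabla B + \nu\Delta u + f,
\label{MHD1}\\
\partial_t B + u\cdot\nabla B - B\cdot\nabla u = \eta\Delta B,
\qquad \nabla\cdot u=\nabla\cdot B=0, \label{MHD2}
\end{gather}
in $\Omega=\{(x,y)\in\TT\times\RR_+\}$, where $\TT=\RR/2\pi\mathbb Z$.
A uniform field crosses the wall, so that $B=e_2+\nabla^\perp A$ with
$\nabla^\perp=(\partial_y,-\partial_x)$. The wall is rigid and insulating:
\begin{equation}\label{MHD3}
u=0,\qquad \partial_yA=|D_x|A \qquad\hbox{on } y=0 .
\end{equation}
The second condition says that $B$ continues to a potential field in $y<0$ which
tends to $e_2$. We write
$$
\nu=\lambda\delta,\qquad \eta=\delta/\lambda ,
$$
and we let $\delta\to0$ with the magnetic Prandtl number $\lambda^2=\nu/\eta$ fixed.

The formal limit is ideal MHD. Since Alfv\'en waves leave the wall along the field
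lines, the ideal system needs one boundary condition besides $u_2=0$. This is already
visible on \emph{plane} fields $u=(\bar u(t,y),0)$, $B=(\bar b(t,y),1)$,
for which ideal MHD reduces to
\begin{equation}\label{wave}
\partial_t\bar u=\partial_y\bar b,\qquad \partial_t\bar b=\partial_y\bar u .
\end{equation}
The missing condition is expected to come from the boundary layer of Hartmann
\cite{Har}, which is the steady plane solution
\begin{equation}\label{Hartmann}
\bar u=U\,V(y/\delta),\qquad \bar b=\lambda U\,V(y/\delta),\qquad V(Y)=1-e^{-Y}
\end{equation}
of \eqref{MHD1}--\eqref{MHD3}. Matching with this layer gives Stewartson's
condition \cite{Ste}, which for plane fields reads
\begin{equation}\label{Stew}
\bar b=\lambda\,\bar u\qquad\hbox{on } y=0 .
\end{equation}
It predicts that an Alfv\'en wave is reflected with the coefficient
$(1-\lambda)/(1+\lambda)$, whatever its amplitude; see \cite{SJCD} for its use in
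models of the Earth's core. Plane solutions do converge to the solution of
\eqref{wave}, \eqref{Stew} (Lemma \ref{lem-plane}). The question we address is whether
\eqref{Stew} still describes the limit when the solutions are allowed to depend on $x$.

A magnetic field often helps in the inviscid limit. A tangential field stabilizes the
boundary layer \cite{GVP,LXY}. A transverse field can prevent strong layers from forming
in regimes where only the viscosity tends to zero \cite{CLX1,CLX2}. When both
coefficients vanish, there are convergence results under structural assumptions
\cite{WX}, and conditional results \cite{NTTZ} in the spirit of Kato's criterion \cite{Kato}.
In a geophysical scaling, Ekman--Hartmann layers are stable when their Reynolds number is
small \cite{DDG} or under a spectral assumption \cite{Rou}, and linear instability implies
nonlinear instability \cite{DG}.

On the other hand, numerical computations going back to Lock \cite{Lock,Tak,LA} show that the
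Hartmann layer is unstable to Tollmien--Schlichting waves at large Reynolds number.
Turbulent Hartmann layers are expected to exert more friction than laminar ones \cite{AL}.
For the Navier--Stokes equations, growing Tollmien--Schlichting modes were constructed in
\cite{GGN}, and neutral modes in \cite{CWZ}. Travelling waves bifurcating from neutral modes
were obtained in \cite{BGI} under a spectral assumption, and in \cite{LWZ} for Poiseuille flow.
For MHD, the closest work is that of Liu, Yang and Zhang \cite{LYZ}, who constructed
growing modes in a different scaling, the Prandtl--Hartmann regime.

Such instabilities are known to invalidate boundary layer expansions \cite{Gr,DG,GN}.
However, the perturbations in these works stay in a thin layer and are followed for a
vanishing time, so they disappear in the energy norm. To our knowledge, it has remained
open whether an instability of the Hartmann layer can change the ideal limit itself.
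We prove that it can, for every $0<\lambda<1$. This range contains all liquid metals.
In short:
\begin{itemize}
\item a smooth Alfv\'en wave of large amplitude, initially away from the wall, is reflected
in violation of \eqref{Stew} if suitable forces are applied, although these forces tend to
zero in $H^s$ with $s$ arbitrarily large;
\item without force, there are solutions which converge to a constant state violating
\eqref{Stew}, so that the limit of the data does not determine the limit of the solutions.
\end{itemize}

The mechanism is as follows. The Reynolds number of the layer \eqref{Hartmann} is
$R=U\delta/\nu=U/\lambda$, which does not depend on $\delta$. A wave of amplitude $r$ in the
layer therefore changes the wall stress by a multiple of $r^2$, uniformly in $\delta$.
Alfv\'en waves carry this change into the interior.

The main difficulty is to lead a smooth solution onto such a wave, and to keep it there for
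$O(1/\delta)$ periods, without knowing whether it is stable. Heuristically,
$$
\delta\,\dot r=\kappa\, r\,\bigl(U_*(r)-U(t)\bigr),
$$
where $U(t)$ is the velocity outside the layer and $U_*(r)$ is the branch of travelling waves.
We do not solve this equation for $r$. We prescribe $r(t)$, solve for $U(t)$,
and then find the incoming Alfv\'en wave which produces $U(t)$. The direction of the bifurcation
plays no role. As in \cite{Gr,GN}, the construction is carried to an arbitrarily high order,
and as in \cite{GN} the remainder is treated as a force.

Section \ref{sec-linear} contains the spectral analysis, and Section \ref{sec-approx} the
travelling waves and their modulation. The main results are proved in Section \ref{sec-nonlinear}.


\subsection{The equations in the layer}

Set $(T,X,Y)=(t,x,y)/\delta$ and let $\langle\cdot\rangle$ be the average in $X$.
In these variables we write
$$
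u=\bar u\,e_1+\nabla^\perp\phi,\qquad B=\bar b\,e_1+e_2+\nabla^\perp a,
$$
where $\bar u,\bar b$ do not depend on $X$ and $\Phi=(\phi,a)$ has zero average.
The unforced equations, with a periodic pressure, are equivalent to the mean equations
\begin{equation}\label{mean}
\partial_T\bar u=\partial_Y\bigl(\bar b+\lambda\bar u_Y+S\bigr),\qquad
\partial_T\bar b=\partial_Y\bigl(\bar u+\lambda^{-1}\bar b_Y+E\bigr),
\end{equation}
with the stress and the electromotive force
$$
S=S[\Phi]=\langle\phi_X\phi_Y-a_Xa_Y\rangle,\qquad
E=E[\Phi]=\partial_Y\langle a\,\phi_X\rangle ,
$$
together with the equations for the oscillating vorticity and magnetic potential,
\begin{equation}\label{osc}
\partial_T(\Delta\phi,a)+L_{\bar u,\bar b}\,\Phi+Q(\Phi)=0 .
\end{equation}
Here
$$
L_{\bar u,\bar b}\,\Phi=\begin{pmatrix}
\bar u\Delta\phi_X-\bar u_{YY}\phi_X-\bar b\Delta a_X+\bar b_{YY}a_X-\Delta a_Y-\lambda\Delta^2\phi\\
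\bar u\,a_X-\bar b\,\phi_X-\phi_Y-\lambda^{-1}\Delta a\end{pmatrix},
$$
and $Q(\Phi)$ is the part with zero average of
$(\nabla^\perp\phi\cdot\nabla\Delta\phi-\nabla^\perp a\cdot\nabla\Delta a,\ \nabla^\perp\phi\cdot\nabla a)$.
The boundary conditions are $\bar u=\bar b=\phi=\phi_Y=0$ and $a_Y=|D_X|a$ on $Y=0$.
The departure from \eqref{Stew} will be measured by
\begin{equation}\label{def-Sigma}
\Sigma[\Phi]=\int_0^\infty e^{-Y}\bigl(S[\Phi]-\lambda E[\Phi]\bigr)\,dY .
\end{equation}


\subsection{Main results}

In what follows, convergence in $L^2$ means that the difference tends to zero in $L^2(\Omega)$.

\begin{theorem}\label{theo-main}
Let $0<\lambda<1$. There exist $w\in C_c^\infty(0,\infty)$ and two distinct smooth plane
solutions $(u^S,B^S)$ and $(u^*,B^*)$ of ideal MHD on $0\le t\le3$, with the same initial datum
$$
u_0=(w(y),0),\qquad B_0=(w(y),1),
$$
such that the following holds. The first one satisfies \eqref{Stew}. The second one satisfies
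$$
\bar b^*(t,0)>\lambda\,\bar u^*(t,0)\qquad\hbox{for } 2<t\le3 .
$$
Moreover, for arbitrarily large $s$ and $N$:
\begin{itemize}
\item[(i)] The unforced plane solutions of \eqref{MHD1}--\eqref{MHD3} with datum $(u_0,B_0)$
converge to $(u^S,B^S)$ in $L^\infty(0,3;L^2)$ as $\delta\to0$.
\item[(ii)] There are forces with $\|f^\delta\|_{H^s([0,3]\times\Omega)}\to0$, and smooth solutions
of \eqref{MHD1}--\eqref{MHD3} with these forces and the same datum $(u_0,B_0)$, which converge
to $(u^*,B^*)$ in $L^\infty(0,3;L^2)$.
\item[(iii)] If $(u_0,B_0)$ is replaced by suitable plane data which converge to it in $H^s$, then
(i) and (ii) remain true, with
$$
\|f^\delta\|_{H^s([0,3]\times\Omega)}\le\delta^N .
$$
\end{itemize}
\end{theorem}

No source is added to the induction equation. The second result uses no force at all.

\begin{theorem}[Non-uniqueness of the limit without force]\label{theo-unforced}
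Let $0<\lambda<1$. For every sufficiently large $U_*$ outside a countable set, there exist
constants $(U,\cB)$ arbitrarily close to $(U_*,\lambda U_*)$, with
$$
\cB>\lambda U,
$$
and, along a sequence $\delta\to0$, smooth travelling wave solutions of \eqref{MHD1}--\eqref{MHD3}
with $f=0$ which converge in $L^\infty(\RR;L^2)$ to the constant plane field
$(\bar u,\bar b)=(U,\cB)$.

The unforced plane solutions that start from the $x$-averages of these waves have the same limiting
datum. They converge in $L^2$, locally uniformly in $t\ge0$, to the different plane field
$$
(\bar u,\bar b)=(U,\cB)+\frac{\cB-\lambda U}{1+\lambda}\,(1,-1)\,\mathbf 1_{\{y<t\}} .
$$
\end{theorem}

In both theorems the gap between the two limits may be small, but it is independent of $\delta$.
The solutions are also solutions in three dimensions, independent of the third variable.
We do not treat $\lambda\ge1$, and we do not know whether the force can be removed from
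Theorem \ref{theo-main}. The transverse field is essential to the proofs, which give no
information on the corresponding problem for the Navier--Stokes equations.


\subsection{Boundary layer spaces}

We consider functions of $Y\ge0$ and of a phase $\theta\in\TT$, with $\partial_X=k\partial_\theta$
for some $k>0$. Let $H^m_\beta$ be the space of functions $g$ with $e^{\beta Y}g\in H^m$. We set
$$
\cX^m_\beta=\bigl\{(\phi,a)\in H^{m+4}_\beta\times H^{m+4}_\beta:\ \phi=\phi_Y=0\hbox{ on }Y=0\bigr\},
$$
$$
\cY^m_\beta=H^m_\beta\times H^{m+2}_\beta\times H^{m+5/2}(\TT),
$$
where all functions are real and have zero average in $\theta$. For $0\le\beta\le k/2$ and $m\ge0$,
the elliptic operator
\begin{equation}\label{def-P}
\cP\Phi=\bigl(-\lambda\Delta^2\phi,\ -\lambda^{-1}\Delta a,\ (a_Y-k|D_\theta|a)|_{Y=0}\bigr)
\end{equation}
is an isomorphism from $\cX^m_\beta$ to $\cY^m_\beta$, as one sees by Fourier series in $\theta$.


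\section{Linear instability}\label{sec-linear}

In this section we construct neutral modes of the Hartmann layer, and we show that they increase
the stress on the wall.

\subsection{Neutral modes}

We linearize \eqref{osc} at \eqref{Hartmann}, with $U=\lambda R$, and we look for
\begin{equation}\label{mode}
\Phi=\Re\Bigl(e^{ik(X-cUT)}\bigl(\varphi(Y),\lambda\psi(Y)\bigr)\Bigr).
\end{equation}
With $\Delta_k=\partial_Y^2-k^2$ and $\eps=1/(ikR)$, the pair $W=(\varphi,\psi)$ must solve
\begin{gather}
(V-c)\Delta_k\varphi-V''\varphi-\lambda^2(V\Delta_k\psi-V''\psi)
=\eps\Delta_k(\Delta_k\varphi+\psi'),\label{OS1}\\
\lambda^2\bigl((V-c)\psi-V\varphi\bigr)=\eps(\Delta_k\psi+\varphi'),\label{OS2}\\
\varphi(0)=0,\qquad \varphi'(0)=0,\qquad \psi'(0)-k\psi(0)=0 .\label{OS3}
\end{gather}
Let $\cL(k,c,R):H^4\times H^4\to L^2\times H^2\times\CC^3$ be the corresponding operator on
$\RR_+$, boundary conditions included.

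The system \eqref{OS1}--\eqref{OS2} has order six. Its coefficients are entire in $Y$ and converge
exponentially as $Y\to+\infty$. The exponents $\kappa$ of the limiting system are $\pm k$ and the four
roots of
$$
\det\left[\begin{pmatrix}1-c&-\lambda^2-\eps\kappa\\-\lambda^2-\eps\kappa&\lambda^2(1-c)\end{pmatrix}
-\eps(\kappa^2-k^2)\right]=0 .
$$
Let $c$ be real and $k,R>0$. No root is purely imaginary, since a real symmetric matrix would then have a
nonreal eigenvalue. Letting $c\to-\infty$, we see that two roots have a negative real part.
Thus the system has an exponential dichotomy, its decaying solutions form a space of dimension three,
and $\cL$ is Fredholm of index zero. The same holds with a sufficiently small exponential weight.

We define
$$
\Lambda=\frac1{2\lambda}\log\frac{1+\lambda}{1-\lambda},\qquad
\hat c_*=(1-\lambda^2)\Lambda,\qquad
\hat R_*=\frac{(1-\lambda^2)^2}{2\pi^2\hat c_*^{\,5}} .
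$$

\begin{theorem}[Neutral modes]\label{theo-spectral}
Let $0<\lambda<1$. There exist $k_0>0$ and real analytic functions $c(k),R(k)>0$ on $(0,k_0)$, with
$$
c(k)\sim\hat c_*k,\qquad R(k)\sim\hat R_*k^{-6}\qquad\hbox{as }k\to0,
$$
such that the following holds.
\begin{itemize}
\item[(a)] The kernel of $\cL(k,c(k),R(k))$ is spanned by one vector $W$, and
$(\partial_c\cL)W$, $(\partial_R\cL)W$ form a basis over $\RR$ of the cokernel.
For $R$ slightly less than $R(k)$ there is a mode with $\Im c>0$.
\item[(b)] For all $k$ outside a countable set, $\cL(nk,c(k),R(k))$ is invertible for every
integer $n\ge2$.
\item[(c)] The neutral mode \eqref{mode} satisfies $\Sigma[\Phi]>0$.
\end{itemize}
\end{theorem}


\subsection{Linear estimates on a complex path}

We fix an integer $n\ge1$ and set
\begin{equation}\label{window}
k=nh,\qquad c=h\hat c,\qquad R=h^{-6}\hat R ,
\end{equation}
where $h>0$ is small and $(\hat c,\hat R)$ lies in a small complex neighborhood $\cN$ of
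$(\hat c_*,\hat R_*)$. Thus $|\eps|\approx h^5$. Constants may depend on $\lambda$ and $n$,
but not on $h,\hat c,\hat R$. Let
$$
\mathsf N=\begin{pmatrix}1&-\lambda^2\\-\lambda^2&\lambda^2\end{pmatrix},\qquad
\mathsf J=\begin{pmatrix}1&0\\0&\lambda^2\end{pmatrix},\qquad P=V\mathsf N-c\,\mathsf J .
$$
The matrix $\mathsf N$ is positive definite because $\lambda<1$. For the four roots above,
$\eps\kappa^2$ is now close to an eigenvalue of $\mathsf N$. Hence the dichotomy, and the count of
three decaying solutions, remain valid for the complex parameters \eqref{window}. We have
$\det P=\lambda^2F$, where
$$
F=(V-c)^2-\lambda^2V^2=(1-\lambda^2)(V-V_+)(V-V_-),\qquad V_\pm=\frac{c}{1\mp\lambda}.
$$
We write $F_\infty=(1-c)^2-\lambda^2$.

There are two critical points, $V=V_\pm$. Following the classical rule for the Orr--Sommerfeld
equation \cite{DR}, we pass below them. Fix $\vartheta\in C_c^\infty(0,\infty)$, with $\vartheta\ge0$ and
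$|\vartheta'|\le1/10$, which is positive at the two points $\hat c_*/(1\mp\lambda)$. Let $\Gamma$ be the path
$$
Y=\gamma(\tau)=\tau-ih\,\vartheta(\tau/h),\qquad\tau\ge0 .
$$
On $\Gamma$, a prime denotes $\partial_Y=\gamma_\tau^{-1}\partial_\tau$. The path is real near $0$ and
near infinity. A decaying solution of \eqref{OS1}--\eqref{OS2} on $\Gamma$ extends to an entire solution,
and so gives a decaying solution on $\RR_+$ with the same Cauchy data at $0$. We use the weights
$$
\rho=h+1-e^{-\tau},\qquad d=(h^5/\rho)^{1/2},\qquad\varpi=e^{-k\tau/2}.
$$
If $\cN$ and $h$ are small, then on $\Gamma$
\begin{equation}\label{onGamma}
\Im V\le0,\qquad |V|+|c|+|F'|\le C\rho,\qquad |F|\approx\rho^2,\qquad |F-F_\infty|\le Ce^{-\tau}.
\end{equation}
For $Z\in C^1(\Gamma;\CC^2)$ we define
$$
\|Z\|=\sup_\Gamma\frac{\rho^2}{h^3\varpi}\bigl(|Z|+d|Z'|\bigr).
$$
Since $\rho\ge h$, we have $|Z|+\rho|Z'|\le C\|Z\|\varpi$.

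\begin{lemma}[Fast part]\label{lem-fast}
The operator $P-\eps\partial_Y^2$ has a linear right inverse $\cG$ such that
$\|\cG G\|\le Ch$ for all continuous $G$ with $|G|\le h^4\varpi/\rho$.
\end{lemma}

\begin{proof}
We use the following fact \cite[Lecture 6, Proposition 1]{Cop}. Suppose that a matrix function
$\mathsf M$ on $\RR_+$ is bounded by $C_0$, that the real parts of its eigenvalues have modulus at least
$1/C_0$, and that its derivative is small enough in terms of $C_0$. Then $\dot z=\mathsf Mz$ has an exponential
dichotomy, with constants depending only on $C_0$.

Let $p$ be an eigenvalue of $P$, with unit eigenvector $z$. By \eqref{onGamma}, $|p|\approx\rho$.
Also $p=V(\mathsf Nz,z)-c(\mathsf Jz,z)$, so that $\Im p\le|\Im c|$. Since $1/\eps=ikR$ and $\cN$ is small, the number
$\gamma_\tau^2d^2p/\eps$ has modulus comparable to one and argument in $[-3\pi/4,3\pi/4]$.

In the variable $\varsigma=\int_0^\tau d^{-1}$, the equation $PZ-\eps Z''=G$ becomes a first order system for
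$(Z,dZ')$, with a source $O(|G|/\rho)$ and the matrix
$$
\mathsf M=\gamma_\tau\begin{pmatrix}0&I\\ d^2P/\eps&0\end{pmatrix}
+\begin{pmatrix}0&0\\0&d_\tau I\end{pmatrix}.
$$
We have $d\le h^2$ and $d/\rho\le h$. Hence $d_\tau$ and $\partial_\varsigma\mathsf M$ are $O(h)$, and the system has a
uniform dichotomy. As $\partial_\varsigma\log(\varpi/\rho^2)=O(h)$, its Green function gives a solution with
$|Z|+d|Z'|\le Ch^4\varpi/\rho^2$.
\end{proof}

\begin{lemma}[Slow part]\label{lem-slow}
Consider on $\Gamma$ the system
$$
F\xi'=q+G_1,\qquad q'=k^2F\xi+G_2 .
$$
For $G_1=G_2=0$ it has a solution with $q_0(0)=1$, $h|\xi_0|+|q_0|\le Ce^{-k\tau}$, and
\begin{equation}\label{xi0}
-\xi_0(0)=\frac1{kF_\infty}+I_0(c)+\frac{i\pi}{F_\infty}+O(h).
\end{equation}
Here $I_0$ is holomorphic, real for real $c$, and $I_0(c)=-\Lambda/c+O(|\log h|)$.

In general it has a solution, linear in $(G_1,G_2)$, with $q(0)=0$ and $|\xi|+|q|/h\le CJ\varpi$, where
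$$
J=\sup_{\tau\ge0}\int_\tau^\infty e^{-k(\tau'-\tau)}\frac{|G_1|}{\varpi\rho^2}(\tau')\,d\tau'
+h^{-2}\sup_\Gamma\frac{|G_2|}{\varpi}.
$$
\end{lemma}

\begin{proof}
We solve the Riccati equation $\Xi'=1/F-k^2F\Xi^2$ in the form $\Xi=-1/(kF_\infty)+\Theta$, that is
$$
\Theta(Y)=-\int_Y^\infty\Bigl(\frac1F-\frac F{F_\infty^2}+\frac{2kF}{F_\infty}\Theta-k^2F\Theta^2\Bigr).
$$
The first two terms add up to $O(e^{-\tau}/\rho^2)$, whose integral is $O(e^{-\tau}/\rho)$. On bounded sets for the
norm $\sup\rho e^\tau|\Theta|$, the last two terms contribute $O(he^{-\tau})$ and define a contraction. Therefore
$$
|\Theta|\le Ce^{-\tau}/\rho,\qquad \Theta(0)=-I+O(h),\qquad
I=\int_\Gamma\Bigl(\frac1F-\frac F{F_\infty^2}\Bigr)dY .
$$
We put $q_0=\exp\int_0^Yk^2F\Xi$ and $\xi_0=\Xi q_0$. Since $k^2F\Xi=-k+O(he^{-\tau})$, we have
$|q_0|\approx e^{-k\tau}$. Also $|\Xi|\le C/h$.

To compute $I$, we use $dY=dV/(1-V)$ and
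$$
\frac1{1-V}\Bigl(\frac1F-\frac1{F_\infty}\Bigr)=\frac1{2\lambda c}\sum_\pm\frac{\pm1}{(1-V_\pm)(V-V_\pm)} .
$$
The path passes below both poles, and the two residues add up to $1/F_\infty$. Thus $I=I_0+i\pi/F_\infty$, with
$$
I_0=\frac1{2\lambda c}\sum_\pm\frac{\pm1}{1-V_\pm}\log\frac{1-V_\pm}{V_\pm}
+\frac{\frac32(1-\lambda^2)-2c}{F_\infty^2}.
$$
This proves \eqref{xi0}. For the inhomogeneous system, $z=\xi-\Xi q$ and $q$ satisfy
$$
(q_0z)'=q_0\,(G_1/F-\Xi G_2),\qquad (q/q_0)'=(k^2Fz+G_2)/q_0 .
$$
Integrating the first equation from infinity gives $|z|\le CJ\varpi$. Integrating the second from $0$ then gives
$|q|\le ChJ\varpi$, and the bound on $\xi=z+\Xi q$ follows.
\end{proof}


\subsection{The dispersion relation}

To a solution $W=(\varphi,\psi)$ we associate
\begin{equation}\label{def-q}
q=(V-c)\varphi'-V'\varphi-\lambda^2(V\psi'-V'\psi)-\eps\Delta_k(\varphi'+\psi),
\end{equation}
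which is proportional to its total pressure. Equation \eqref{OS1} is equivalent to
\begin{equation}\label{q-prime}
q'=k^2\bigl((V-c)\varphi-\lambda^2V\psi-\eps\Delta_k\varphi\bigr).
\end{equation}
Let $\mu=e^{-i\pi/4}\sqrt{kRc}$, so that $\eps\mu^2=-c$ and $|\mu|\approx h^{-2}$.

\begin{prop}\label{prop-disp}
For the parameters \eqref{window}, there is a unique decaying solution of \eqref{OS1}--\eqref{OS2} with
$q(0)=1$, $\varphi'(0)=0$ and $\psi'(0)=k\psi(0)$. It depends analytically on $(k,c,R)$, and
\begin{equation}\label{disp}
\cD:=\frac{\varphi(0)}{c-1/\mu}=\frac1{kF_\infty}+I_0(c)+\frac{i\pi}{F_\infty}-\frac1{c^2\mu}+O(h).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: splitting.} Let
$$
\mathbf e=(V-c,\,V),\qquad \ell=\bigl(2V'-\lambda^2V,\ \lambda^2(V-c-2V')\bigr),
$$
so that $P\mathbf e=(F,0)$ and $\ell\cdot\mathbf e=F'$. We look for $W=\xi\mathbf e+Z$, where
\begin{gather}
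F\xi'=q+\ell\cdot Z,\qquad q'=k^2(F\xi-\eps\varphi),\label{split1}\\
PZ-\eps Z''=\eps\bigl((\xi\mathbf e)''+\mathsf TW\bigr),\qquad
\mathsf TW=\bigl(-(1+k^2)\varphi,\ \varphi'-k^2\psi\bigr).\label{split2}
\end{gather}
Let us check that $W$ is then a solution. The second row of \eqref{split2} is \eqref{OS2}. The first row reads
$$
F\xi=(V-c)\varphi-\lambda^2V\psi-\eps\Delta_k\varphi+\eps\varphi .
$$
The first equation of \eqref{split1} is $(F\xi)'=q+\ell\cdot W$, and by \eqref{OS2},
$$
\ell\cdot W=2V'(\varphi-\lambda^2\psi)+\eps(\Delta_k\psi+\varphi').
$$
Hence $q$ is given by \eqref{def-q}, and the second equation of \eqref{split1} is \eqref{q-prime}.

\medskip
\emph{Step 2: three decaying solutions.} Given $q_*\in\CC$ and $\alpha\in\CC^2$, let
$$
K=|q_*|+|\alpha|/h,\qquad Z_0=(\alpha_1e^{-\mu Y},\ \alpha_2e^{-\lambda\mu Y}).
$$
On $\Gamma$ we have $|Z_0|+h^2|Z_0'|\le ChKe^{-\tau/(Ch^2)}$. It follows that $\|Z_0\|\le CK$, and that
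\begin{equation}\label{res-Z0}
|PZ_0-\eps Z_0''|=|V\mathsf NZ_0|\le CKh^4\varpi/\rho .
\end{equation}
Let $Z=Z_0+Z_1$ with $\|Z_1\|<\infty$. We solve \eqref{split1} with $q(0)=q_*$ by Lemma \ref{lem-slow}.
The term $\ell\cdot Z_0$ contributes at most $ChK$ to $J$, since it lives in a layer of width $h^2$.
The term $\ell\cdot Z_1$ contributes at most $Ch^3(h^{-3}+h^{-1})\|Z_1\|$.
The term $k^2\eps\varphi$ contributes at most $Ch^5\sup(|\xi|+|Z|)/\varpi$, and is handled by a Neumann series.
We obtain a solution, linear in $(q_*,\alpha,Z_1)$, with
\begin{equation}\label{est-xi}
|\xi-q_*\xi_0|+|q-q_*q_0|/h\le C\bigl(hK+\|Z_1\|\bigr)\varpi .
\end{equation}
Put $K_1=K+\|Z_1\|$. Using \eqref{split1}, its derivative and \eqref{onGamma}, we get
$$
h|\xi|+|q|+\rho^2|\xi'|+\rho^3|\xi''|\le CK_1\varpi .
$$
Since $|\mathbf e|\le C\rho$, this implies
$$
\bigl|\eps\bigl((\xi\mathbf e)''+\mathsf TW\bigr)\bigr|\le CK_1h^5(\rho^{-2}+h^{-1})\varpi\le CK_1h^4\varpi/\rho .
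$$
By Lemma \ref{lem-fast} and \eqref{res-Z0}, the affine map
$$
Z_1\mapsto\cG\Bigl[\eps\bigl((\xi\mathbf e)''+\mathsf TW\bigr)-V\mathsf NZ_0\Bigr]
$$
has values of norm at most $Ch(K+\|Z_1\|)$. It is therefore a contraction, and its fixed point satisfies
$\|Z_1\|\le ChK$. This gives a decaying solution $W$, which is linear in $(q_*,\alpha)$.

\medskip
\emph{Step 3: boundary values.} At $Y=0$ we have $\mathbf e=(-c,0)$, $\mathbf e'=(1,1)$, $F=c^2$, and
$$
\xi=q_*\xi_0(0)+O(hK),\qquad c^2\xi'=q_*+O(hK),\qquad |Z_1|+h^2|Z_1'|\le Ch^2K .
$$
Consequently
\begin{align*}
\varphi(0)&=-c\,q_*\xi_0(0)+\alpha_1+O(h^2K),\\
\varphi'(0)&=q_*\bigl(\xi_0(0)-1/c\bigr)-\mu\alpha_1+O(K),\\
\psi'(0)-k\psi(0)&=q_*\xi_0(0)-\lambda\mu\alpha_2+O(K).
\end{align*}
Up to $O(h)$, the linear map
$$
(q_*,\alpha/h)\mapsto\bigl(q(0),\ h\varphi'(0),\ h(\psi'(0)-k\psi(0))\bigr)
$$
is bounded and triangular, with diagonal $(1,-h^2\mu,-\lambda h^2\mu)$. So it is uniformly invertible.
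The decaying solutions form a space of dimension three, so we have found all of them.
Existence and uniqueness follow. So does analyticity, since the solution is given by the inverse of
an analytic family of operators.

For the boundary values $(1,0,0)$ we get $K=O(1)$ and $\alpha_1=(\xi_0(0)-1/c)/\mu+O(h^2)$. Thus
$$
\varphi(0)=-\Bigl(c-\frac1\mu\Bigr)\xi_0(0)-\frac1{c\mu}+O(h^2),
$$
and \eqref{disp} follows from \eqref{xi0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-spectral}, (a) and (b)]
Let $W$ be the solution of Proposition \ref{prop-disp}. The kernel of $\cL$ is $\CC W$ if $\cD=0$, and is trivial
otherwise. As $h\to0$, uniformly on $\cN$,
\begin{gather}
h\cD\to\frac1{n(1-\lambda^2)}-\frac\Lambda{\hat c},\label{lim1}\\
\cD-\frac1{kF_\infty}-I_0(c)\to\frac{i\pi}{1-\lambda^2}-\frac{e^{i\pi/4}}{(n\hat R)^{1/2}\,\hat c^{5/2}} .\label{lim2}
\end{gather}
These functions are holomorphic in $(\hat c,\hat R)$, so their derivatives converge too.

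Take $n=1$. For real $(\hat c,\hat R)$, the two terms subtracted in \eqref{lim2} are real. Hence
$(h\Re\cD,\Im\cD)$ converges in $C^1$ to
$$
\Bigl(\frac1{1-\lambda^2}-\frac\Lambda{\hat c},\ \ \frac\pi{1-\lambda^2}-\frac1{(2\hat R)^{1/2}\,\hat c^{5/2}}\Bigr).
$$
This map has a nondegenerate zero at $(\hat c_*,\hat R_*)$. So for small $h=k$ there is a unique real zero of $\cD$
nearby. It tends to $(\hat c_*,\hat R_*)$, and $\partial_c\cD$, $\partial_R\cD$ are independent over $\RR$ there.
By the implicit function theorem it is analytic in $k$. This defines $c(k)$ and $R(k)$.

We have $\cL W=(c-1/\mu)\cD\,\mathbf j$, where $\mathbf j$ is the unit vector of the target space corresponding to
$\varphi(0)$. When $\cD=0$, the vector $\mathbf j$ is not in the range, because a preimage would be a multiple of $W$.
Differentiating, we find that modulo the range
$$
(\partial_c\cL)W=(c-1/\mu)\,\partial_c\cD\ \mathbf j,\qquad
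(\partial_R\cL)W=(c-1/\mu)\,\partial_R\cD\ \mathbf j .
$$
These vectors form a real basis of the cokernel. By \eqref{lim1} and \eqref{lim2}, the arguments of $\partial_c\cD$ and
$\partial_R\cD$ tend to $0$ and $\pi/4$. The complex root $c$ of $\cD$ therefore satisfies $\Im\,\partial_Rc<0$.
This proves (a).

Now fix $n\ge2$. The operators $\cL(nk,c(k),R(k))$, $0<k<k_0$, form an analytic family of Fredholm operators of index
zero. Along this family the limit in \eqref{lim1} is $(1/n-1)/(1-\lambda^2)\ne0$. So they are invertible for small $k$,
with a threshold depending on $n$. By the analytic Fredholm theorem, they are invertible outside a discrete subset of
$(0,k_0)$. The union of these sets over $n$ is countable, which proves (b).
\end{proof}


\subsection{The excess stress}

We prove Theorem \ref{theo-spectral} (c), after decreasing $k_0$. By \eqref{OS3} and the decay at infinity,
$\Delta_k\varphi$ and $\Delta_k\psi$ do not both vanish. We normalize the mode by
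$$
\|\Delta_k\varphi\|_{L^2}^2+\|\Delta_k\psi\|_{L^2}^2=1 .
$$
Multiply the first row of the linearization of \eqref{osc} by $\phi$ and the second by $\Delta a$. Here
$\partial_T=-cU\partial_X$. We add and integrate by parts. The terms $(\bar b\phi_X+\phi_Y)\Delta a$ cancel.
The only boundary term is a multiple of $\langle a_X|D_X|a\rangle=0$. We obtain the energy identity
$$
\int_0^\infty\bigl(\bar u_YS+\bar b_YE\bigr)\,dY
=\int_0^\infty\bigl\langle\lambda|\Delta\phi|^2+\lambda^{-1}|\Delta a|^2\bigr\rangle\,dY=\frac\lambda2 .
$$
The left side is $U\int e^{-Y}(S+\lambda E)$. Moreover $\int e^{-Y}E=\int e^{-Y}\langle a\phi_X\rangle$ and
$\langle a\phi_X\rangle=-\frac12\lambda k\Im(\varphi\bar\psi)$. Hence
\begin{equation}\label{Sigma-Pi}
U\,\Sigma[\Phi]=\frac\lambda2+\lambda\int_0^\infty e^{-Y}\Pi\,dY,\qquad \Pi=\lambda^2kR\,\Im(\varphi\bar\psi).
\end{equation}
It suffices to show that the last integral tends to zero with $k$.

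Let $G=\Delta_k\psi+\varphi'$. Equation \eqref{OS2} reads $i\lambda^2kR\,((V-c)\psi-V\varphi)=G$. Multiplying by
$\bar\psi$ and by $\bar\varphi$ gives $V\Pi=\Re(G\bar\psi)$ and $(V-c)\Pi=\Re(G\bar\varphi)$. Therefore
\begin{equation}\label{bd-Pi}
|\Pi|\le|G|\,\frac{2|\psi|+|\varphi|}{V+c}.
\end{equation}
Integrating $\Delta_k$ from $Y=0$ with the conditions \eqref{OS3}, we find
$$
|\varphi|+|\psi-\psi(0)e^{kY}|\le CY^{3/2}e^{kY},\qquad|\varphi'|\le CY^{1/2}e^{kY}.
$$
In particular $e^{-Y/2}G$ is bounded in $L^2$. On $(0,c/2)$ we have $V\le c/2$, so \eqref{OS2} yields
$$
\|\psi\|_{L^2(0,c/2)}\le\|\varphi\|_{L^2(0,c/2)}+C|\eps|/c\le Ck^2 .
$$
Thus $|\psi(0)|\le Ck^{3/2}$, and the fraction in \eqref{bd-Pi} is bounded by $C(1+Y)^{3/2}e^{kY}$.

Finally, $(\varphi,\psi)$ is bounded in $H^2_{loc}([0,\infty))$, hence relatively compact in $C^1_{loc}([0,\infty))$.
Let $(\varphi_\infty,\psi_\infty)$ be a limit point as $k\to0$. By \eqref{OS2}, $\psi_\infty=\varphi_\infty$.
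By \eqref{OS1}, in the sense of distributions,
$$
(1-\lambda^2)(V\varphi_\infty'-V'\varphi_\infty)'=0 .
$$
Since $\varphi_\infty(0)=0$, the function $\varphi_\infty$ is a multiple of $V$. Since $\varphi_\infty'(0)=0$, it vanishes.
So the fraction in \eqref{bd-Pi} tends to zero at each $Y>0$. By dominated convergence and the Cauchy--Schwarz
inequality, $\int e^{-Y}|\Pi|\to0$. In view of \eqref{Sigma-Pi}, Theorem \ref{theo-spectral} is proved.


\section{Approximate solutions}\label{sec-approx}

From now on we fix $k_*\in(0,k_0)$ outside the exceptional set of Theorem \ref{theo-spectral}.
We put $U_*=\lambda R(k_*)$ and $\sigma_*=c(k_*)U_*$, and we denote by $\Phi_*(\theta,Y)$ the neutral mode.
The goal of this section is the following statement.

\begin{theorem}\label{theo-approx}
There is a smooth plane solution $(u^*,B^*)$ of ideal MHD on $0\le t\le3$, with
$\bar u^*(0)=\bar b^*(0)=w\in C_c^\infty(1,4)$ and $\bar b^*(t,0)>\lambda\bar u^*(t,0)$ for $2<t\le3$,
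which has the following property. For any $s,N$ and all small $\delta$, there are smooth fields $u_\app$, $A_\app$,
$p_\app$, with $\nabla\cdot u_\app=0$, which satisfy \eqref{MHD3} and, with $B_\app=e_2+\nabla^\perp A_\app$,
\begin{gather*}
\partial_tu_\app+u_\app\cdot\nabla u_\app+\nabla p_\app-B_\app\cdot\nabla B_\app-\nu\Delta u_\app=\cR_u,\\
\partial_tA_\app+u_\app\cdot\nabla A_\app-u_{\app,1}-\eta\Delta A_\app=\cR_A,\\
\|(\cR_u,\cR_A)\|_{H^s([0,3]\times\Omega)}\le\delta^N .
\end{gather*}
The remainder $\cR_A$ vanishes for $t+y<1$. For each $j$, the derivatives of order $j$ of $(u_\app,B_\app)$ are
$O(\delta^{-j-1})$ in $L^\infty$. The initial fields are plane, with $(\bar u,\bar b)$ supported in $[1,4]$ and
converging to $(w,w)$ in $C^\infty$. Finally,
$$
(u_\app,B_\app)\to(u^*,B^*)\qquad\hbox{in }L^\infty(0,3;L^2).
$$
\end{theorem}


\subsection{Travelling waves}

We first solve the steady mean equations. Write $\bar u=U+v$ and $\bar b=\cB+g$, with $v,g$ decaying in $Y$.
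Then \eqref{mean} and the boundary conditions become
\begin{equation}\label{layer}
\lambda v_Y+g=-S,\qquad\lambda^{-1}g_Y+v=-E,\qquad v(0)=-U,
\end{equation}
and $\cB=-g(0)$. The two equations can be rewritten as
$$
(\partial_Y+1)(\lambda v+g)=-(S+\lambda E),\qquad(\partial_Y-1)(\lambda v-g)=-(S-\lambda E).
$$
So for $U\in\RR$ and $S,E\in H^j_\beta(\RR_+)$, with $0<\beta<1$, there is a unique solution in $H^{j+1}_\beta$.
Integrating the second equation from infinity gives
\begin{equation}\label{jump}
\cB=\lambda U+\int_0^\infty e^{-Y}(S-\lambda E)\,dY .
\end{equation}

We look for a wave whose oscillating part is $r\Phi(\theta,Y)$, with $\theta=k(X-\sigma T)$. The unknown is
$\cW=(\Phi,\sigma,U)$. Let $(\bar u,\bar b)$ be given by \eqref{layer} with the data $(U,r^2S[\Phi],r^2E[\Phi])$.
Let $\mathfrak n(\Phi)\in\CC$ be the $L^2$ product of the first Fourier coefficient of $\Phi$ with that of $\Phi_*$,
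normalized so that $\mathfrak n(\Phi_*)=1$. We define
$$
\cF(\cW;r,k)=\Bigl(-\sigma\partial_X(\Delta\phi,a)+L_{\bar u,\bar b}\Phi+rQ(\Phi),\ \
(a_Y-k|D_\theta|a)|_{Y=0},\ \ \mathfrak n(\Phi)-1\Bigr).
$$
This is a polynomial map from $\cX^m_\beta\times\RR^2$ to $\cY^m_\beta\times\CC$, which also depends polynomially on
$(r,k)$. Its zeros give exact solutions of \eqref{mean}--\eqref{osc}. Since $v,g\in H^{m+3}_\beta$, counting derivatives
shows that
\begin{equation}\label{gain}
\cF-(\cP\Phi,0)\quad\hbox{is a polynomial map into }\cY^{m+1}_\beta\times\CC .
\end{equation}

\begin{prop}\label{prop-waves}
There exist $\beta_0,r_*>0$ and zeros $\cW_*(r,k)$ of $\cF$, defined for $|r|\le2r_*$ and $k$ near $k_*$,
with $\cW_*(0,k_*)=(\Phi_*,\sigma_*,U_*)$, such that:
\begin{itemize}
\item $\cW_*$ is smooth with values in $\cX^m_{\beta_0}\times\RR^2$, for every $m$;
\item for every $m$ and every $\beta\in[\beta_0/2,\beta_0]$, the derivative $D_\cW\cF$ at $\cW_*(r,k)$ is an isomorphism from
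$\cX^m_\beta\times\RR^2$ to $\cY^m_\beta\times\CC$;
\item writing $\cW_*(r,k_*)=(\Phi_*(r),\sigma_*(r),U_*(r))$, we have $\Sigma(r):=\Sigma[\Phi_*(r)]>0$.
\end{itemize}
\end{prop}

\begin{proof}
At $r=0$ the mean fields are those of the Hartmann layer. Hence $\cF$ vanishes at $(\Phi_*,\sigma_*,U_*;0,k_*)$,
and its derivative in $\Phi$ there acts separately on each Fourier mode. On the mode $n\ge1$ it is
$\cL(nk_*,c(k_*),R(k_*))$, restricted to $\varphi(0)=\varphi'(0)=0$, up to nonzero factors in each row and column.

On this mode, the inclusion $\cY^1_\beta\subset\cY^0_\beta$ has norm $O(1/n)$. By \eqref{gain}, the derivative is therefore a
small perturbation of $\cP$ on the modes $n\ge n_0$, for some $n_0$, and it is uniformly invertible there. We choose
$\beta_0<\min(1,k_*/4)$ smaller than the moduli of the real parts of all the exponents at infinity of the modes $n<n_0$.
For $2\le n<n_0$, invertibility follows from Theorem \ref{theo-spectral} (b).

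For $n=1$ we use Theorem \ref{theo-spectral} (a), and the fact that $(c,R)\mapsto(\sigma,U)=(\lambda cR,\lambda R)$ is a local
diffeomorphism. The two real variations of $(\sigma,U)$ account for the cokernel, and $\mathfrak n$ fixes the kernel.
So $D_\cW\cF$ is an isomorphism for $m=0$, uniformly in $\beta\in[\beta_0/2,\beta_0]$.

The implicit function theorem, with $m=0$ and $\beta=\beta_0$, gives the branch. For small $r_*$ and $k$ near $k_*$, the
derivative along the branch stays invertible for all these $\beta$. By \eqref{gain} and the invertibility of $\cP$,
both statements pass from $m$ to $m+1$ on the same set of parameters. The last assertion follows from
Theorem \ref{theo-spectral} (c) by continuity.
\end{proof}


\subsection{Formal construction}

Let $M$ be a large integer. We prescribe the amplitude and the wave number:
$$
r(t)=r_0(t)+\delta^M,\qquad
r_0(t)=\begin{cases}r_*e^{-1/(t-2)},&t>2,\\0,&t\le2,\end{cases}\qquad k=\delta\lfloor k_*/\delta\rfloor .
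$$
The unknown $\cW=(\Phi,\sigma,U)$ now depends on the slow time $t\in\RR$, and the phase is
$$
\theta=\frac k\delta\Bigl(x-\int_0^t\sigma\Bigr).
$$
As $k/\delta$ is an integer, functions of $\theta$ are periodic in $x$.

\medskip
\emph{The mean fields.} Suppose that $U(t)$, $S(t,Y)$ and $E(t,Y)$ are given. We solve \eqref{mean} approximately by
\begin{equation}\label{mean-app}
(\bar u,\bar b)=\sum_{j=0}^M\delta^j\Bigl[(u_j,b_j)(t,y)+(v_j,g_j)(t,Y)\Bigr].
\end{equation}
The pair $(v_0,g_0)$ solves \eqref{layer} with the data $(U,S,E)$. For $j\ge1$, $(v_j,g_j)$ solves \eqref{layer} with the data
$$
\Bigl(0,\ \int_Y^\infty\partial_tv_{j-1},\ \int_Y^\infty\partial_tg_{j-1}\Bigr).
$$
We put $\cB(t)=-\sum_j\delta^jg_j(t,0)$. The interior terms solve
\begin{equation}\label{outer}
\partial_tu_j-\partial_yb_j=\lambda\,\partial_y^2u_{j-1},\qquad
\partial_tb_j-\partial_yu_j=\lambda^{-1}\partial_y^2b_{j-1},
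\end{equation}
with $u_{-1}=b_{-1}=0$. We prescribe their Cauchy data \emph{on the wall}: $(u_0,b_0)=(U,\cB)$ and $(u_j,b_j)=0$ for $j\ge1$,
on $y=0$. Thus
\begin{equation}\label{dAlembert}
u_0\pm b_0=(U\pm\cB)(t\pm y).
\end{equation}
Integrating along the characteristics, we see by induction that $u_j$ and $b_j$ are finite linear combinations of the functions
\begin{equation}\label{form}
y^l\,U^{(j+l)}(t\pm y),\qquad y^l\,\cB^{(j+l)}(t\pm y),\qquad l\ge0 .
\end{equation}
The fields \eqref{mean-app} vanish on $y=0$. In the variables $(t,y)$, they satisfy the mean equations up to the remainder
\begin{equation}\label{mean-rem}
\delta^M\partial_t(v_M,g_M)-\delta^{M+1}\partial_y^2(\lambda u_M,\lambda^{-1}b_M).
\end{equation}

\emph{The oscillating part.} We take $S=r^2S[\Phi]$ and $E=r^2E[\Phi]$. We insert $r\Phi$ and \eqref{mean-app} in \eqref{osc}, and
divide by $r$. Then $\partial_T$ is replaced by
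$$
-\sigma\partial_X+\delta\,(\partial_t+\dot r/r).
$$
In the terms \eqref{form} we set $y=\delta Y$, and we keep their Taylor polynomials of order $M$ in $\delta$. The equation, together with
the boundary condition on $a$ and the normalization of $\Phi$, then takes the form
\begin{equation}\label{eq-slow}
\cR(\cW):=\cF(\cW;r,k)+\delta\,\cK(\cW)=0 .
\end{equation}
The last two components of $\cK$ are zero. The others consist of $(\partial_t+\dot r/r)(\Delta\phi,a)$, and of the terms of
$L_{\bar u,\bar b}\Phi$ produced by the positive powers of $\delta$ in the mean fields. They are polynomial expressions in $\delta$, $Y$,
$\dot r/r$ and finitely many derivatives of $r$ and $\cW$, involving bounded linear operations at fixed $t$. Every term contains a
derivative of $\Phi$, or $\Phi$ itself, as a factor. In particular $\cK$ is local in time.


\subsection{Estimates}

For a family of functions $G$ of $(t,\theta,Y)$, we write $G=\tO(\delta^j)$ if, for all $i,m$ and all $\beta\in[\beta_0/2,\beta_0)$,
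there is a constant $C$ such that
$$
\sup_{t\in\RR}\|\partial_t^iG(t)\|_{H^m_\beta}\le C\delta^j|\log\delta|^C
$$
for small $\delta$. We use the same notation for functions of $t$ alone. These classes are stable under differentiation.
They are also stable under multiplication by $Y$, which only costs an arbitrarily small part of the weight.

\begin{lemma}\label{lem-Newton}
There exists $\cW=\cW_*(r_0(t),k_*)+\tO(\delta)$ such that $\cR(\cW)=\tO(\delta^{M+1})$, and such that the last two components of
$\cR(\cW)$ vanish.
\end{lemma}

\begin{proof}
We first check that $\dot r/r=\tO(1)$. For $t>2$ let $z=1/(t-2)$. Then $|r_0^{(i)}|\le C(1+z)^{2i}e^{-z}$.
This is at most $C|\log\delta|^{2i}r_0$ if $z\le2M|\log\delta|$, and at most $C\delta^M$ otherwise.
Hence $|r^{(i)}|\le C|\log\delta|^{2i}r$, which gives the claim.

The structure of $\cK$ now implies the following. If $\cW=\tO(1)$ and $\cW'=\tO(\delta^j)$, then
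$$
\cK(\cW)=\tO(1),\qquad\cK(\cW+\cW')-\cK(\cW)=\tO(\delta^j).
$$
Let $\cW_0=\cW_*(r(t),k)$, and let $\mathsf L(t)$ be the derivative $D_\cW\cF$ at this point. By Proposition \ref{prop-waves},
$\mathsf L^{-1}$ and its time derivatives are bounded in all the spaces considered, uniformly in $t$ and $\delta$. We define
$$
\cW_{j+1}=\cW_j+\cW'_j,\qquad\cW'_j=-\mathsf L^{-1}\cR(\cW_j).
$$
We claim that $\cR(\cW_j)=\tO(\delta^{j+1})$ and $\cW_j-\cW_0=\tO(\delta)$. This is true for $j=0$, since
$\cR(\cW_0)=\delta\cK(\cW_0)$. If it is true for $j$, then $\cW'_j=\tO(\delta^{j+1})$ and
$$
\cR(\cW_{j+1})=\bigl[\cF(\cW_j+\cW_j')-\cF(\cW_j)-\mathsf L\cW_j'\bigr]+\delta\bigl[\cK(\cW_j+\cW_j')-\cK(\cW_j)\bigr].
$$
The first bracket is $\tO(\delta^{j+2})$, because $\cF$ is polynomial and both $\cW_j$ and $\cW_{j+1}$ are $\cW_0+\tO(\delta)$.
The second term is $\tO(\delta^{j+2})$ as well. This proves the claim.

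The last two components of $\cR$ are affine in $\cW$ and vanish at $\cW_0$. So they vanish at each step.
We take $\cW=\cW_M$, and we recall that $r-r_0=\delta^M$ and $|k-k_*|\le\delta$.
\end{proof}


\subsection{Proof of Theorem \ref{theo-approx}}

Let $\cW=(\Phi,\sigma,U)$ be given by Lemma \ref{lem-Newton}. Fix $\zeta\in C_c^\infty(1,4)$ equal to one near $[2,3]$.
Let $(\bar u,\bar b)$ be the fields \eqref{mean-app} built from the data
$$
\bigl(\zeta U,\ \zeta^2r^2S[\Phi],\ \zeta^2r^2E[\Phi]\bigr).
$$
In the variables $(t,x,y)$, we set
$$
u_\app=\bar u\,e_1+\nabla^\perp(\delta\zeta r\phi),\qquad A_\app=-\int_y^\infty\bar b+\delta\zeta ra .
$$
The boundary conditions \eqref{MHD3} hold exactly. All the layer terms vanish for $t\le1$. By \eqref{form}, for $0\le t\le3$ the interior terms
are supported in $\{t+y\ge1,\ y\le4\}$. Each derivative in $(t,x,y)$ costs a factor $\delta^{-1}$, up to logarithms, which gives the
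$L^\infty$ bounds.

\medskip
\emph{The remainder.} The mean equations hold up to \eqref{mean-rem}. Equation \eqref{osc} holds up to $\tO(\delta^M)$ on $0\le t\le3$.
For $t\le2$ this is because $r=\delta^M$. For $2\le t\le3$ the cutoff plays no role in \eqref{eq-slow}, which is local in time,
so Lemma \ref{lem-Newton} applies. The Taylor remainders of the interior terms add $\tO(\delta^{M+1})$, since they grow polynomially in $Y$
and are multiplied by derivatives of $\Phi$.

The average of $\cR_A$ is the primitive, vanishing at infinity, of the second component of \eqref{mean-rem}. It equals
$$
-\delta^{M+1}\Bigl(\int_Y^\infty\partial_tg_M+\lambda^{-1}\partial_yb_M\Bigr).
$$
The oscillating part of $\cR_A$ is the error in the second row of \eqref{osc}. In particular $\cR_A=0$ for $t+y<1$.

Let $\cR_1$ be the first component of \eqref{mean-rem}. Let $\cR_2$ be the error in the oscillating part of the vorticity equation, which is
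$\delta^{-2}$ times the error in the first row of \eqref{osc}. We put $\cR_u=(\cR_1,-\partial_x^{-1}\cR_2)$. The field
$$
\partial_tu_\app+u_\app\cdot\nabla u_\app-B_\app\cdot\nabla B_\app-\nu\Delta u_\app-\cR_u
$$
has zero curl, and its first component has zero average. It is thus the gradient of a periodic function $-p_\app$. For small $\delta$ we obtain
$$
\|(\cR_u,\cR_A)\|_{H^s([0,3]\times\Omega)}\le\delta^{M-s-3},
$$
and we choose $M\ge N+s+3$.

\medskip
\emph{The limit.} The contribution of the layer terms to $(u_\app,B_\app)$ is $O(\delta^{1/2}|\log\delta|^C)$ in $L^2(\Omega)$.
By Lemma \ref{lem-Newton} and \eqref{jump}, the Cauchy data on the wall converge in $C^\infty(\RR)$ to
\begin{equation}\label{traces}
U^0=\zeta\,U_*(r_0),\qquad\cB^0=\lambda U^0+\zeta^2r_0^2\,\Sigma(r_0).
\end{equation}
These functions belong to $C_c^\infty(1,4)$ and do not depend on $M$. By \eqref{dAlembert}, the interior part converges smoothly to the solution
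$$
\bar u^*\pm\bar b^*=(U^0\pm\cB^0)(t\pm y)
$$
of \eqref{wave}. At $t=0$ we have $\bar u^*=\bar b^*=w:=\frac12(U^0+\cB^0)$. For $2<t\le3$ and $y=0$,
$$
\bar b^*-\lambda\bar u^*=r_0^2\,\Sigma(r_0)>0 .
$$
Theorem \ref{theo-approx} follows.


\section{Nonlinear instability}\label{sec-nonlinear}

It remains to remove the source from the induction equation. This can be done without exponential loss, because in two dimensions the
magnetic potential is transported as a scalar.

\begin{lemma}\label{lem-induction}
Let $u$ be smooth, divergence free and zero on $y=0$, with derivatives of order $j$ of size $O(\delta^{-j-1})$ in $L^\infty$ for each $j$.
Let $G\in H^\infty([0,3]\times\Omega)$ vanish near $\{t=y=0\}$. For each $s$ there is an integer $C_s$, depending only on $s$, such that the solution of
$$
\partial_tA'+u\cdot\nabla A'-\eta\Delta A'=G,\qquad(\partial_yA'-|D_x|A')|_{y=0}=0,\qquad A'|_{t=0}=0
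$$
satisfies, for small $\delta$,
$$
\|A'\|_{H^s([0,3]\times\Omega)}\le\delta^{-C_s}\|G\|_{H^{C_s}([0,3]\times\Omega)} .
$$
\end{lemma}

\begin{proof}
The compatibility conditions hold to all orders, so $A'$ is smooth. The derivatives $\partial^\gamma=\partial_t^i\partial_x^j$ preserve the boundary
condition, and $|D_x|\ge0$. Hence, with $L^2(\Omega)$ norms,
$$
\frac12\frac d{dt}\|\partial^\gamma A'\|^2+\eta\|\nabla\partial^\gamma A'\|^2
\le\Bigl(\|\partial^\gamma G\|+C\delta^{-|\gamma|-1}\sum_{|\gamma'|<|\gamma|}\|\nabla\partial^{\gamma'}A'\|\Bigr)\|\partial^\gamma A'\| .
$$
We argue by induction on $|\gamma|$. The sum is controlled in $L^2(0,3)$ by the dissipation at the previous steps, so Gronwall's lemma is not needed.
The initial values of $\partial^\gamma A'$ are computed from the equation. Each step loses a fixed power of $\delta$. The higher derivatives in $y$
are then obtained from the equation, again with the loss of a fixed power of $\delta$.
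\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-main}]
Let $w$ and $(u^*,B^*)$ be given by Theorem \ref{theo-approx}. Let $(u^S,B^S)$ be the solution of \eqref{wave}, \eqref{Stew} with the same datum.
It is smooth, since $w$ vanishes near the wall, and it differs from $(u^*,B^*)$. Assertion (i), for the fixed datum as well as for plane data
converging to it, is Lemma \ref{lem-plane}.

To prove (iii), we apply Theorem \ref{theo-approx} with exponents $s',N'$ much larger than $s,N$. Let $A'$ be given by Lemma \ref{lem-induction},
with $u=u_\app$ and $G=-\cR_A$. Then
$$
u=u_\app,\qquad B=B_\app+\nabla^\perp A'
$$
satisfy \eqref{MHD2} and \eqref{MHD3} exactly. They satisfy \eqref{MHD1} with the force
$$
f^\delta=\cR_u-B\cdot\nabla B+B_\app\cdot\nabla B_\app .
$$
For $s',N'$ large enough, $\|A'\|_{H^{s+4}}\le\delta^{N+s+3}$, and so $\|f^\delta\|_{H^s}\le\delta^N$ for small $\delta$. The initial data and the limit are
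those of the approximate solution.

To prove (ii), let $(\bar u_0^\delta,\bar b_0^\delta)$ be the initial data of the approximate solution, and set
$$
w_1=w-\bar b_0^\delta,\qquad w_2=w-\bar u_0^\delta+\eta\,w_1',
$$
$$
b^c=w_1+t\,w_2',\qquad u^c=w_2-\eta\,\partial_yb^c,\qquad A^c=-\int_y^\infty b^c .
$$
The functions $u^c,b^c$ are supported in $1\le y\le4$ and tend to zero in $C^\infty$. They satisfy
$\partial_tA^c-u^c=\eta\,\partial_y^2A^c$ exactly. We add $(u^ce_1,A^c)$ to $(u_\app,A_\app)$. The initial datum becomes $(u_0,B_0)$,
and the boundary conditions still hold. The interactions with the oscillating part are supported in $y\ge1$, so they are exponentially small.
The only other new error is
$$
(\partial_tu^c-\partial_yb^c-\nu\,\partial_y^2u^c)\,e_1
$$
in the momentum equation, and it tends to zero in $H^s$. We conclude as for (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-unforced}]
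The function $R(k)$ is continuous and tends to infinity as $k\to0$. So every large $U_*$ outside a countable set is equal to $\lambda R(k_*)$ for some
non-exceptional $k_*$. Fix a small $r>0$, and consider the zero $\cW_*(r,k_*)$ of Proposition \ref{prop-waves}. For $\delta=k_*/j$, with $j$ an integer,
it defines an exact unforced solution of \eqref{MHD1}--\eqref{MHD3}, with phase $\theta=j(x-\sigma_*(r)t)$. By \eqref{jump}, its state at infinity is
$$
U=U_*(r),\qquad\cB=\lambda U+r^2\,\Sigma(r)>\lambda U .
$$
The solution differs from this state by $O(\delta^{1/2})$ in $L^2$, uniformly in time. The same is true of its $x$-average, and the last assertion
follows from Lemma \ref{lem-plane} and formula \eqref{reflect} below.
\end{proof}


\appendix

\section{Plane solutions}

For completeness, we justify Stewartson's condition for plane fields. For these, the unforced equations reduce to the linear system
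\begin{equation}\label{plane}
\partial_t\bar u=\partial_y\bar b+\nu\,\partial_y^2\bar u,\qquad
\partial_t\bar b=\partial_y\bar u+\eta\,\partial_y^2\bar b,\qquad(\bar u,\bar b)|_{y=0}=0 .
\end{equation}
The solution $(\bar u^S,\bar b^S)$ of \eqref{wave}, \eqref{Stew} with datum $(\bar u_0,\bar b_0)$ is given by
\begin{equation}\label{reflect}
\begin{gathered}
\bar u^S+\bar b^S=(\bar u_0+\bar b_0)(t+y),\\
\bar u^S-\bar b^S=\begin{cases}(\bar u_0-\bar b_0)(y-t),&y>t,\\[2pt]
\frac{1-\lambda}{1+\lambda}(\bar u_0+\bar b_0)(t-y),&y<t.\end{cases}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-plane}
Let $(\bar u_0,\bar b_0)$ be the sum of a constant and of an element of $L^2(\RR_+)$. Solutions of \eqref{plane} whose data converge to
$(\bar u_0,\bar b_0)$ in $L^2$ converge to $(\bar u^S,\bar b^S)$ in $L^2$, locally uniformly in $t\ge0$.
\end{lemma}

\begin{proof}
The $L^2$ distance between two solutions does not increase, either for \eqref{plane} or for \eqref{reflect}. By density we may assume that the datum is
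independent of $\delta$, smooth, zero near $y=0$ and constant for large $y$. Then $(\bar u^S,\bar b^S)$ is smooth, and
$$
(\bar u^S,\bar b^S)-\bar u^S(t,0)\,e^{-y/\delta}\,(1,\lambda)
$$
has the right initial and boundary values. It solves \eqref{plane} up to an error $O(\delta^{1/2})$ in $L^2$. The energy inequality gives the result.
\end{proof}


\end{document}
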